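\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\tO}{\tilde{O}}
\newcommand{\cut}{\mathsf{Cut}}
\newcommand{\cov}{\mathsf{Cov}}
\newcommand{\cnt}{\mathsf{Count}}
\newcommand{\tab}{\mathsf{Tab}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}

\title{A Nearly Time-Optimal Dynamic Algorithm for\\ All Minimum Cuts of a Weighted Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The minimum cut of a weighted graph can be computed in near-linear time, and it can be approximated quickly while the graph changes. Maintaining it exactly is much less understood. The known fully dynamic algorithms for general graphs need unit updates. For arbitrary weight changes, nothing faster than recomputing the answer was known.

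We give a randomized fully dynamic algorithm that maintains the exact minimum cut of a weighted $n$-vertex graph in $\tO(n)$ worst-case time per update. Within the same time it maintains the cactus representation of \emph{all} minimum cuts, and it works against an adaptive adversary. The update time matches a known $n^{1-o(1)}$ lower bound under the OMv conjecture. We show that under SETH the same lower bound holds even for graphs with $\tO(n)$ edges.

The algorithm keeps a few slowly changing spanning trees, and after each update it reconstructs the minimum cuts from $\tO(n)$ queries on these trees. The main ingredient is a weighted version of the succinct representation of minimum cuts of Dory and Ghaffari: a list of $\tO(n)$ cuts such that every minimum cut is the union of two of them. Counting how many listed cuts contain each edge then gives an order of the vertices in which all minimum cuts are intervals.
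\end{abstract}

\tableofcontents

\section{Introduction}

The minimum cut of a weighted graph is the cheapest way to split it in two, and it is a basic measure of the reliability of a network. Networks change over time: links are added, fail, or get new capacities. In the \emph{fully dynamic minimum cut} problem these changes arrive one at a time, and after each we must report the weight $\lambda$ of a minimum cut. Often we need more. To reinforce a network we have to know all of its weakest cuts, since repairing one does not help while another remains. There can be $\binom n2$ minimum cuts, but they are described by a structure of size $O(n)$, called the \emph{cactus}~\cite{DKL76}.

\paragraph{Static Algorithms.} In a graph with $n$ vertices and $m$ edges, a minimum cut can be found in $\tO(m)$ time~\cite{Kar00}, and so can the cactus~\cite{KP09,HHS24}.\footnote{$\tO(\cdot)$ hides factors polylogarithmic in $n$.} A randomized linear-time algorithm for finding one minimum cut appeared recently~\cite{GH26}. Running any of these after each update costs $\Omega(n^2)$ time on dense graphs.

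\paragraph{Dynamic Algorithms.} We work in the standard model. The vertex set is fixed, and weights are integers in $\{0,\dots,W\}$ with $W\le n^{O(1)}$, where weight $0$ means that the edge is absent. An \emph{update} sets the weight of one vertex pair to any value in this range. For general graphs, faster algorithms are known in the following cases.

\begin{itemize}
\item \textbf{Small Cuts:} In unweighted graphs with $\lambda\le\lambda_{\max}$, Thorup~\cite{Tho07} obtained update time $\tO(\lambda_{\max}^{14.5}\sqrt n)$, later improved to $\tO(\lambda_{\max}^{5.5}\sqrt n)$~\cite{dVC25}. For $\lambda_{\max}\le 2^{\log^{3/4-\epsilon}n}$ the update time is $n^{o(1)}$~\cite{EHL26}.
\item \textbf{Simple Unweighted Graphs:} Goranci et al.~\cite{GHN23} obtained $\tO(n)$ update time, and Kenneth-Mordoch and Krauthgamer~\cite{KK26} improved it to $\tO(n^{12/13})$. The cactus can be reported in $\tO(n)$ time~\cite{HKMR25}. These algorithms use contractions that are specific to simple graphs.
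\item \textbf{Unit Updates:} In multigraphs, where an update adds or removes one parallel edge, there is a deterministic algorithm with $\tO(n^{3/2})$ update time~\cite{KK26}.
\item \textbf{Approximation:} In weighted graphs, a $(1+o(1))$-approximation of $\lambda$ can be maintained in $n^{o(1)}$ amortized time~\cite{EHL26}.
\end{itemize}

For the exact weighted problem, Nanongkai and Saranurak showed that $O(n^{1-\epsilon})$ update time together with $O(n^{2-\epsilon})$ query time would refute the online matrix-vector multiplication (OMv) conjecture (see~\cite{GHT18}). To our knowledge, the best upper bound has remained recomputation. This leaves a gap between $n$ and $n^2$.

\begin{question}\label{q}
Can the exact minimum cut of a weighted graph be maintained faster than by recomputing it? Can the $n^{1-o(1)}$ lower bound be matched?
\end{question}

With unit updates, one of two things helps. If $\lambda$ is small, a sparse subgraph preserves all minimum cuts. If $\lambda$ is large, a structure built for the near-minimum cuts stays valid for $\Omega(\lambda)$ updates. With weights, both fail at once. A minimum cut may have $\Omega(n^2)$ edges, and a single update may create minimum cuts that were far from minimum a moment earlier.

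\subsection{Our Results}

We give a positive answer to both parts of Question~\ref{q}.

\begin{theorem}\label{thm:main}
There is a randomized fully dynamic algorithm that maintains $\lambda$ and the cactus of all minimum cuts of a weighted graph in $\tO(n)$ worst-case time per update, after $\tO(m+n)$ preprocessing. With high probability all outputs are correct during any polynomial number of updates, even if each update is chosen after seeing the earlier outputs.\footnote{High probability means probability $1-n^{-c}$ for any desired constant $c$. When the graph is disconnected, the output is $\lambda=0$ and the connected components.}
\end{theorem}

\paragraph{Remark on near-optimality.} Theorem~\ref{thm:main} matches the OMv lower bound, which concerns dense graphs. For sparse graphs one could still hope for a bound such as $\tO(\sqrt m)$. We rule this out in Appendix~\ref{sec:lb}. Thus the complexity of the problem is $n^{1\pm o(1)}$ already for nearly sparse graphs, and it does not grow with the density. Table~\ref{tab} compares our result with earlier work.

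\begin{theorem}\label{thm:lb}
Assume the Strong Exponential Time Hypothesis (SETH) for randomized algorithms, and let $\epsilon>0$. No algorithm with polynomial preprocessing maintains $\lambda$ with $O(n^{1-\epsilon})$ amortized update and query time. This holds even for graphs with $\tO(n)$ edges and weights $\tO(n)$.
\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Graphs & Output & Time per update and query\\
\hline
\cite{KK26} & simple, unweighted & $\lambda$ & $\tO(n^{12/13})$\\
\cite{HKMR25} & simple, unweighted & cactus & $\tO(n)$\\
\cite{KK26} & multigraphs, unit updates & $\lambda$ & $\tO(n^{3/2})$, deterministic\\
\cite{EHL26} & weighted & $(1+o(1))\lambda$ & $n^{o(1)}$, amortized\\
Recomputing~\cite{KP09} & weighted & $\lambda$ and cactus & $\tO(m)$\\
\textbf{Here} & weighted & $\lambda$ and cactus & $\tO(n)$\\
\hline
\end{tabular}
\caption{\small Fully dynamic algorithms that work for every value of $\lambda$.}\label{tab}
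\end{table}

\paragraph{Remark on counting cuts.} The cactus also tells us how useful a new link would be, that is, how many minimum cuts it would cross. This is the quantity that Dory and Ghaffari~\cite{DG23} approximate in the distributed setting. We maintain it exactly.

\begin{corollary}\label{cor}
With the guarantees of Theorem~\ref{thm:main}, we can maintain a minimum cut and the number of minimum cuts of a connected graph, and report in $O(\log n)$ time how many minimum cuts separate two given vertices.
\end{corollary}

\subsection{Our Techniques}

We follow Karger's approach~\cite{Kar00}, in which every minimum cut crosses one of a few spanning trees at most twice. Thorup~\cite{Tho07} showed how to maintain such trees with few changes per update. Mukhopadhyay and Nanongkai~\cite{MN20} showed that, given a tree, $\tO(n)$ cut evaluations suffice to find the best such cut. The closest work to ours is~\cite{KK26}. It runs this search on \emph{fixed} trees, which expire after $O(\lambda)$ unit updates. It also notes that the trees can be maintained with existing tools, and singles out the data structure that evaluates cuts as the missing piece.

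We let the trees change, and we evaluate cuts with a two-dimensional table over their Euler tours, in the spirit of Frederickson~\cite{Fre85}. Replacing a tree edge can affect all $m$ edges, but it affects only $O(\log n)$ rows and columns of the table. This already gives the value $\lambda$ in $\tO(n)$ time.

\paragraph{Our Approach for Finding All Minimum Cuts.} The search of~\cite{MN20} discards ties, and we cannot afford to list them. Here we build on the idea of Dory and Ghaffari~\cite{DG23}: let each tree edge keep a short description of the minimum cuts it belongs to, and use the descriptions to count cuts for every edge. In their lemma a tree edge keeps $O(k)$ items, where $k$ is the number of edges in a minimum cut. For us $k$ can be $\Omega(n^2)$, so we need new versions of both steps.
\begin{enumerate}
\item \textbf{Succinct Representation of Weighted Minimum Cuts.} The edges of a tree keep $O(n\log n)$ cuts in total, which we call \emph{records}. Every minimum cut that crosses the tree at most twice is the union of two intersecting records.
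\item \textbf{Building the Cactus by Counting.} For each edge of a sparse subgraph, we count the minimum-weight records that contain it. Prim's algorithm with these counts visits every minimum cut consecutively, and the cactus can be read off the resulting order.
\end{enumerate}

\subsection{Additional Related Work}

\noindent\textbf{Cuts that Respect a Tree.} The restriction of the search to a few tree paths, and the use of monotone matrices on pairs of paths, come from~\cite{MN20,GMW20}. Deterministic ways of finding these paths appear in~\cite{GMW21,KK26}. Our proofs are self-contained, because we need to keep all the ties.

\medskip\noindent\textbf{Cactus Construction.} The near-linear static algorithms~\cite{KP09,HHS24} follow Gabow~\cite{Gab91} and compute a smallest minimum cut containing each vertex and each edge. They read the whole graph. Our use of counts resembles the construction of join trees as maximum-weight spanning trees~\cite{BG81}.

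\medskip\noindent\textbf{Other Dynamic Results.} Sublinear update time is known for weighted planar graphs~\cite{LS11}. For unweighted graphs, a canonical minimum cut can be reported in $\tO(n)$ time~\cite{Ken26}.

\section{High-Level Description of the Algorithm}\label{sec:overview}

A cut \emph{2-respects} a spanning tree if at most two tree edges cross it. A \emph{range query} on a tree asks for the total weight between two disjoint segments of its Euler tour. We maintain suitable trees, and we answer range queries on them in polylogarithmic time. After each update we apply the following static statement.

\begin{theorem}[Cactus from Range Queries]\label{thm:static}
Suppose that we are given polylogarithmically many spanning trees of a connected weighted graph $G$, such that every minimum cut 2-respects one of them. Then $\lambda$ and the cactus can be computed deterministically with $\tO(n)$ range queries and $\tO(n)$ additional time.
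\end{theorem}

\subsection{Finding the Minimum Cuts when $T$ is a Path}

If the tree $T$ is a path, the 2-respecting cuts are its intervals. Consider the intervals that contain the middle vertex; the others are handled recursively. Each possible left end records the cheapest interval that starts there, choosing the shortest in case of a tie. Each possible right end does the same.

Suppose that $[a,b]$ is a minimum cut. Then the records of $a$ and of $b$ are minimum cuts inside $[a,b]$. One reaches $a$, the other reaches $b$, and both contain the middle vertex. Hence their union is $[a,b]$. On a cycle with unit weights, for example, linearly many records describe the quadratically many intervals through the middle. Submodularity makes the records move monotonically, so we can find them with $\tO(n)$ queries.

\subsection{Finding the Minimum Cuts for a General Spanning Tree $T$}

In a general tree, the edges that form a minimum cut with a given tree edge lie on a constant number of paths, which binary search can locate. A heavy path decomposition then splits the problem into \emph{blocks} that behave like the path case.

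It remains to combine the records of different trees. We grow a set of visited vertices, and call a minimum cut \emph{open} if it is partly visited. We show that some edge leaving the visited set lies inside all open cuts. We do not know the open cuts, but we can recognize such an edge, because it lies in the largest number of records. By always following it, we never leave a minimum cut before finishing it.

\section{Discussion}

Our results determine the update time of exact weighted minimum cut up to an $n^{o(1)}$ factor, under either OMv or SETH. Two questions remain. First, randomness is used only to sample the graphs in which we pack trees. A deterministic way to maintain the trees of Lemma~\ref{lem:trees} would derandomize the whole algorithm. Second, we keep one sample for each of the $O(\log (nW))$ possible scales of $\lambda$. It would be interesting to remove this dependence on the weights.

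\section*{Roadmap}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:trees} maintains the trees. Section~\ref{sec:succinct} proves the succinct representation, and Section~\ref{sec:table} implements the range queries that it needs. Section~\ref{sec:cactus} builds the cactus and proves the main theorem. The lower bounds are in Appendix~\ref{sec:lb}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Minimum Cuts and the Cactus}

Fix a root vertex $r$. We identify a cut with its side that avoids $r$, so a \emph{cut} is a nonempty set $S\subseteq V\setminus\{r\}$. For disjoint sets $X,Y$, let $w(X,Y)$ be the total weight of the edges between them, and let $\cut(S)=w(S,V\setminus S)$. Two cuts \emph{cross} if they intersect and neither contains the other. Checking each edge gives the standard identities
\begin{align}
\cut(A)+\cut(B)&=\cut(A\cap B)+\cut(A\cup B)+2w(A\setminus B,B\setminus A),\label{eq:sub}\\
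\cut(A)+\cut(B)&=\cut(A\setminus B)+\cut(B\setminus A)+2w(A\cap B,V\setminus(A\cup B)).\nonumber
\end{align}
Since every cut has weight at least $\lambda$, they imply the following.

\begin{claim}\label{cl:cross}
If two minimum cuts $A,B$ cross, then $A\cap B$, $A\cup B$, $A\setminus B$ and $B\setminus A$ are minimum cuts, and no edge joins $A\cap B$ to $V\setminus(A\cup B)$.
\end{claim}

A minimum cut is \emph{uncrossed} if it crosses no other minimum cut. The uncrossed cuts are pairwise nested or disjoint, so together with $V$ they form a tree under inclusion. The \emph{crossing graph} of a family of cuts joins the pairs that cross. We use the cactus in its rooted form (see also~\cite{Gab91,HHS24}).

\begin{theorem}[\cite{DKL76}]\label{thm:dkl}
Let $G$ be connected, and consider the crossing graph of the minimum cuts that are not uncrossed. For each of its components there is an uncrossed cut that is partitioned by its children $C_1,\dots,C_q$, $q\ge3$, such that the component consists of the unions of at least $2$ and at most $q-1$ consecutive children. The component determines this sequence up to reversal, and different components belong to different uncrossed cuts.
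\end{theorem}

We call the sequence $C_1,\dots,C_q$ a \emph{chain}. The \emph{cactus} is the tree of uncrossed cuts together with its chains, where each vertex is stored at the smallest node that contains it. We name each node by its smallest vertex and its size, and we direct each chain so that $\min C_1<\min C_q$. With these conventions the cactus is a function of $G$ alone.

\subsection{Cover Values and 2-respecting Cuts}

Let $T$ be a spanning tree of $G$ rooted at $r$, and let $D_t$ be the set of vertices below the tree edge $t$. Two tree edges are \emph{orthogonal} if neither is above the other. The cuts that 2-respect $T$ are the sets $D_t$ and the symmetric differences $S(t,t')=D_t\triangle D_{t'}$ for $t\ne t'$. Thus $S(t,t')=D_t\cup D_{t'}$ for orthogonal edges, and $S(t,t')=D_t\setminus D_{t'}$ if $t'$ is below $t$.

An edge \emph{covers} $t$ if it has exactly one endpoint in $D_t$. Let $\cov(t)=\cut(D_t)$, and let $\cov(t,t')$ be the weight of the edges that cover both $t$ and $t'$. An edge crosses $S(t,t')$ exactly when it covers one of the two, so
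\begin{equation}\label{eq:cov}
\cut(S(t,t'))=\cov(t)+\cov(t')-2\cov(t,t').
\end{equation}
If $S(t,t')$ is a minimum cut, then its weight is at most $\cov(t')$. This gives the next claim.

\begin{claim}[\cite{MN20}]\label{cl:half}
If $S(t,t')$ is a minimum cut, then $\cov(t,t')\ge\cov(t)/2>0$.
\end{claim}

\subsection{Tours and Range Queries}

A \emph{tour} of a tree is the cyclic sequence of its directed edges along an Euler tour, with each vertex inserted once, at one of its visits. The two copies of a tree edge split the tour into two segments, whose vertices are the two sides of that edge. We store a tour as a linear sequence that starts anywhere. Linking two trees or removing a tree edge takes $O(1)$ splits and concatenations of these sequences~\cite{HK99,Tar97}.

A \emph{range} is the set of vertices in a cyclic segment of the tour. A \emph{range query} returns $w(X,Y)$ for two disjoint ranges. Each side of a tree edge is a range. Also, $\cov(t,t')$ is the weight between the side of $t$ away from $t'$ and the side of $t'$ away from $t$. By~\eqref{eq:cov}, the weight of any 2-respecting cut takes at most three range queries.

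\section{Dynamic Greedy Tree Packing}\label{sec:trees}

The next lemma follows from the methods of~\cite{TK00,Tho07}. We prove it for weighted updates and for all minimum cuts simultaneously.

\begin{lemma}\label{lem:trees}
We can maintain $O(\log^3n)$ forests of $G$, with $\tO(m+n)$ preprocessing and $\tO(n)$ worst-case update time, such that the following hold.
\begin{enumerate}
\item Each update changes $\tO(1)$ edges of each forest.
\item One designated forest always spans every component of $G$.
\item At any fixed time of a fixed update sequence, if $G$ is connected, then with high probability every minimum cut 2-respects one of the forests that is a spanning tree.
\end{enumerate}
\end{lemma}

\subsection{The Algorithm}

Let $K=\lceil C\ln n\rceil$ for a large constant $C$, let $M=3Kn^2$, and let $\ell=\lceil600K\ln M\rceil$.

For each $p=2^{-i}$, $0\le i\le\lceil\log_2(nW)\rceil$, we keep an unweighted multigraph $H_p$. For each edge $e$, round $pw(e)$ up or down at random to an integer $X_e$ with expectation $pw(e)$. Put $\min\{X_e,3K\}$ copies of $e$ in $H_p$. When $e$ is updated, we draw $X_e$ again. So $H_p$ has at most $M$ edges, and each update inserts or deletes at most $3K$ of them.

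In each $H=H_p$ we keep the \emph{greedy packing} $F_1,\dots,F_\ell$. The \emph{load} $L_j(e)$ of an edge $e$ of $H$ is the number of forests among $F_1,\dots,F_j$ that contain it. The forest $F_j$ is the minimum spanning forest of $H$ with respect to $L_{j-1}$, with ties broken by a fixed order of all possible edges.

Each $F_j$ is maintained by sparsification~\cite{EGIN97}, in its simplest form. Take a balanced binary tree with a leaf for each vertex $v$, holding the edges of $H$ whose smaller endpoint is $v$. Each node stores the minimum spanning forest of the edges below it, computed from the forests of its children. Changing one edge or one load requires recomputing $O(\log n)$ nodes, in $\tO(n)$ time. Initialization takes $\tO(m+n)$ time.

\subsection{Analysis}

\begin{claim}\label{cl:recourse}
Inserting or deleting one edge of $H$ changes $L_j$ by at most $2j$ in $\ell_1$ norm, and changes at most $4j$ edges of $F_j$.
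\end{claim}

\begin{proof}
By symmetry, consider deleting an edge $e$, and use primes for the new packing. We show by induction on $j$ that $L'_j(f)\ge L_j(f)$ for all $f\ne e$. This is clear if $L'_{j-1}(f)>L_{j-1}(f)$ or if $f\notin F_j$. Otherwise $f\in F_j$ and $L'_{j-1}(f)=L_{j-1}(f)$. Then $f$ was the first edge, by load and tie-breaking order, across some partition of $V$ into two parts. The other loads did not decrease, so it is still first, and $f\in F'_j$.

The total load does not increase, since spanning forests do not grow when an edge is deleted. Hence the loads of the edges $f\neq e$ increase by at most $L_j(e)\le j$ in total. This proves the first bound. The second holds because $L_j-L_{j-1}$ is the indicator vector of $F_j$.
\end{proof}

\begin{claim}\label{cl:pack}
Suppose that every cut of $H$ has at least $\kappa$ edges, where $0<\kappa\le3K$. Then every cut with at most $\frac{11}{9}\kappa$ edges 2-respects some $F_j$.
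\end{claim}

\begin{proof}
A $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees~\cite{NW61,Tut61}. Applying this to $H$ with every edge doubled gives at least $\kappa$ spanning trees that use each edge at most twice. So for any nonnegative edge costs, a minimum spanning tree has at most a $2/\kappa$ fraction of the total cost.

Let $\Phi_j=\sum_e1.1^{L_j(e)}$. The tree $F_j$ is also a minimum spanning tree for the costs $1.1^{L_{j-1}(e)}$, so $\Phi_j\le(1+0.2/\kappa)\Phi_{j-1}$. Since $\Phi_0\le M$ and $\ln M\le\ell/(200\kappa)$, every edge $e$ has
\[
L_\ell(e)\le\frac{\ln M+0.2\,\ell/\kappa}{\ln1.1}<\frac{2.2\,\ell}{\kappa}.
\]
On average, a tree therefore crosses the given cut fewer than $2.2\cdot\frac{11}{9}<3$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
After each change of $H_p$, we update $F_1,\dots,F_\ell$ in order. By Claim~\ref{cl:recourse}, the structure for $F_j$ receives $O(j)$ changes. This gives the update time and the first property. The first forest of $H_1$ has the second property.

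For the third property, take $p=1$ if $\lambda<2K$, and otherwise take $p$ with $K\le p\lambda<2K$. Karger's sampling theorem~\cite{Kar99} says the following. If the edges of a multigraph are kept independently, each with its own probability, and every cut has expected size at least $3(d+2)\epsilon^{-2}\ln n$ with $\epsilon\le1$, then with probability $1-O(n^{-d})$ all cuts are within a factor $1\pm\epsilon$ of their expectations. The numbers $X_e$ form such a sample, in which all copies of $e$ but one are kept with probability $1$. So with high probability, every cut $S$ has $(1\pm0.1)p\,\cut(S)$ edges before we cap the multiplicities. For $p=1$ this holds with certainty.

Let $\kappa=0.9p\lambda\le3K$. After capping, every cut of $H_p$ still has at least $\kappa$ edges. Every minimum cut of $G$ has at most $1.1p\lambda=\frac{11}{9}\kappa$ edges in $H_p$. Claim~\ref{cl:pack} completes the proof.
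\end{proof}

\section{Succinct Representation of Weighted Min Cuts}\label{sec:succinct}

Fix a spanning tree $T$ of a connected graph $G$. The following is our weighted counterpart of the representation lemma of~\cite{DG23}.

\begin{lemma}[Succinct Representation]\label{lem:succinct}
There is a list of $O(n\log n)$ cuts that 2-respect $T$, called records, with the following property. Every minimum cut that 2-respects $T$ is the union of two intersecting, possibly equal, records that are minimum cuts. The records and their weights can be computed with $O(n\log^2n)$ range queries and $\tO(n)$ additional time.
\end{lemma}

Each record is stored as its one or two tree edges. We make all the sets $D_t$ records, so it remains to handle the cuts $S(t,t')$.

A tree path is \emph{vertical} if it is part of a path from the root to a leaf. A \emph{block} consists of \emph{rows} $t_1,\dots,t_\alpha$, which are edges of one vertical path listed from bottom to top, and \emph{columns} $t'_1,\dots,t'_\beta$, which are edges of one vertical path. It must be of one of two kinds.
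\begin{itemize}
\item[(i)] Every row is orthogonal to every column, and the columns are listed from bottom to top.
\item[(ii)] Every row is strictly above every column, and the columns are listed from top to bottom.
\end{itemize}
The \emph{size} of the block is $\alpha+\beta$, and its cuts are $S_{a,b}=S(t_a,t'_b)$.

\begin{claim}\label{cl:block}
A block has a list of at most $\alpha+\beta$ of its cuts, such that each minimum cut $S_{a,b}$ is the union of two intersecting minimum cuts from the list. The list can be computed with $O((\alpha+\beta)\log n)$ range queries and $\tO(\alpha+\beta)$ time.
\end{claim}

\begin{proof}
In case (i), set $X_a=D_{t_a}$ and $Y_b=D_{t'_b}$. In case (ii), set $X_a=D_{t_a}\setminus D_{t_1}$ and $Y_b=D_{t_1}\setminus D_{t'_b}$. In both cases $S_{a,b}=X_a\cup Y_b$, the sets $X_a$ and $Y_b$ grow with their indices, and $X_\alpha\cap Y_\beta=\emptyset$. Hence intersections and unions of the cuts $S_{a,b}$ correspond to coordinatewise minima and maxima of their indices.

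Let $f(a,b)=\cut(S_{a,b})$. Let $b^*(a)$ be the smallest $b$ that minimizes $f(a,b)$, and let $a^*(b)$ be the smallest $a$ that minimizes $f(a,b)$. We list all the cuts $S_{a,b^*(a)}$ and $S_{a^*(b),b}$.

Suppose that $f(a,b)=\lambda$. No entry is smaller than $\lambda$, so $S_{a,b^*(a)}$ and $S_{a^*(b),b}$ are minimum cuts, with $b^*(a)\le b$ and $a^*(b)\le a$. Their union is $S_{a,b}$, and both contain the nonempty set $S_{1,1}$.

To compute the list, note that~\eqref{eq:sub} gives, for $a<a'$ and $b<b'$,
\[
f(a,b)+f(a',b')\le f(a,b')+f(a',b).
\]
If we had $b=b^*(a')<b^*(a)=b'$, then $f(a',b)\le f(a',b')$ would imply $f(a,b)\le f(a,b')$, contradicting the choice of $b^*(a)$. So $b^*$ is nondecreasing. We compute it for the middle row by scanning the columns. We then recurse on the earlier rows with the columns up to this value, and on the later rows with the columns from this value on. Each of the $O(\log n)$ levels evaluates $O(\alpha+\beta)$ entries. The function $a^*$ is computed in the same way.
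\end{proof}

It now suffices to find blocks of total size $O(n\log n)$ that include every minimum cut $S(t,t')$.

\begin{proof}[Proof of Lemma~\ref{lem:succinct} for a vertical path]
Form a block of kind (ii) whose rows are the upper half of the edges and whose columns are the lower half. Recurse on both halves. Every pair of distinct edges is a row and a column of one block. For a path with $h$ edges, the total size is $O(h\log n)$.
\end{proof}

\subsection{A Proof for a General Tree}

We first restrict the possible partners of each tree edge.

\begin{claim}\label{cl:four}
For each tree edge $t$, we can find with $O(\log n)$ range queries at most four vertices such that, whenever $S(t,t')$ is a minimum cut, $t'$ lies on the tree path from $t$ to one of them.
\end{claim}

\begin{proof}
Let $Z$ be either side of $t$. List its vertices in tour order, from one copy of $t$ to the other, and give $v\in Z$ the mass $w(\{v\},V\setminus Z)$. The total mass is $\cov(t)$. Let $z_1$ and $z_2$ be the first vertices at which the prefix mass reaches $\frac13\cov(t)$ and $\frac23\cov(t)$, respectively. The mass of a prefix is one range query, so binary search finds them. A contiguous part of the list that avoids both $z_1$ and $z_2$ has mass at most $\frac13\cov(t)$.

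Suppose that $t'$ lies inside $Z$ and that $S(t,t')$ is a minimum cut. Let $X\subseteq Z$ be the side of $t'$ away from $t$. It is contiguous in the list, and its mass is $\cov(t,t')$. By Claim~\ref{cl:half} this is at least $\frac12\cov(t)$, so $X$ contains $z_1$ or $z_2$. The path from $t$ to any vertex of $X$ uses $t'$. Taking two vertices from each side of $t$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:succinct}]
A heavy path decomposition~\cite{ST83} partitions the edges of $T$ into vertical paths, such that every tree path shares edges with $O(\log n)$ of them, and these can be listed in $O(\log n)$ time. Pairs $t,t'$ on the same heavy path are handled by the construction for a vertical path. The resulting blocks have total size $O(n\log n)$.

Say that $t$ \emph{lists} a heavy path if that path shares an edge with one of the four paths of Claim~\ref{cl:four}. For distinct heavy paths $P,Q$, let $E_{P,Q}$ be the set of edges of $P$ that list $Q$. These sets have total size $O(n\log n)$, and sorting produces the nonempty ones. If $t\in P$, $t'\in Q$ and $S(t,t')$ is a minimum cut, then $t\in E_{P,Q}$ and $t'\in E_{Q,P}$.

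Consider a pair $P,Q$ for which both sets are nonempty. The paths are vertical and edge-disjoint, so an edge of one that is above some edge of the other is above all of it. In particular, this cannot happen in both directions. Name the paths so that no edge of $Q$ is above an edge of $P$. Then each edge of $E_{P,Q}$ is either orthogonal to all of $Q$ or above all of $Q$. The two types form the rows of a block of kind (i) and a block of kind (ii), both with columns $E_{Q,P}$. Blocks without rows are dropped.

All blocks together have size $O(n\log n)$, and they include every minimum cut $S(t,t')$. We take their lists from Claim~\ref{cl:block} as the remaining records.
\end{proof}

\section{Maintaining the Cut Information}\label{sec:table}

We now answer range queries while both the graph and the tree change.

\begin{lemma}\label{lem:table}
Let $F$ be a forest on $V$. After $\tO(m+n)$ preprocessing, we can support the following operations deterministically and in the worst case: changing a weight of $G$ in $\tO(1)$ time, inserting or deleting an edge of $F$ in $\tO(n)$ time, and answering a range query in $\tO(1)$ time.
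\end{lemma}

\begin{proof}
Store each tour in the leaves of a 2-3 tree, with subtree sizes so that positions can be located. There are $O(n)$ nodes in total. For a node $x$, let $V(x)$ be the set of vertices among the leaves below it. For all pairs of nodes $x,y$, including nodes of different tours, define
\[
\tab[x,y]=\sum_{u\in V(x)}\ \sum_{v\in V(y)}w(u,v),
\]
where $w(u,u)=0$. The table is symmetric. We store only its nonzero entries, keeping each row in a balanced search tree. Each edge contributes to $O(\log^2n)$ entries.

\paragraph{Range queries.} A range is a disjoint union of $O(\log n)$ sets $V(x)$. So a range query is a sum of $O(\log^2n)$ entries.

\paragraph{Weight changes.} If $w(u,v)$ changes by $\Delta$, then for every ancestor $x$ of $u$ and every ancestor $y$ of $v$ we add $\Delta$ to $\tab[x,y]$ and to $\tab[y,x]$. Here a leaf counts as its own ancestor. For preprocessing, we build the 2-3 trees and perform $m$ weight changes.

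\paragraph{Forest changes.} We perform $O(1)$ splits and concatenations, and create or remove the two leaves of the changed edge. These leaves contain no vertex, so their rows are zero. Regard each internal node whose subtree changes as destroyed and created again. There are $O(\log n)$ such nodes. Entries between surviving nodes remain correct.

Delete the rows and columns of the destroyed nodes, and process the new internal nodes by increasing height. Let $x$ have children $x_i$, which have survived or have already been processed. For each surviving or processed node $y$, set $\tab[x,y]=\tab[y,x]=\sum_i\tab[x_i,y]$. Then set $\tab[x,x]=\sum_i\tab[x_i,x]$. Each destroyed or new node costs $\tO(n)$ time.
\end{proof}

\section{Computing the Cactus}\label{sec:cactus}

We turn to Theorem~\ref{thm:static}. Apply Lemma~\ref{lem:succinct} to each given tree. Every record is a cut and some record is a minimum cut, so $\lambda$ is the smallest weight of a record. Let $\cR$ be the list of all records of weight $\lambda$, with repetitions allowed. It has $\tO(n)$ members, and
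\begin{equation}\label{eq:star}
\text{every minimum cut is the union of two intersecting members of }\cR.
\end{equation}

\subsection{Ordering the Vertices}

For an edge $e$, let $\cnt(e)$ be the number of members of $\cR$ that contain both endpoints of $e$.

\begin{claim}\label{cl:J}
With $\tO(n)$ range queries and time, we can find a connected spanning subgraph $J$ of $G$ with $\tO(n)$ edges, such that $J[S]$ is connected for every minimum cut $S$. Within the same bound we can compute $\cnt(e)$ for all $e\in J$.
\end{claim}

\begin{proof}
Start with the union of the given trees. A member of the form $D_t$ or $D_t\setminus D_{t'}$ is connected in its own tree. For a member $D_t\cup D_{t'}$, Claim~\ref{cl:half} gives $w(D_t,D_{t'})>0$. We repeatedly halve one of the two ranges, keeping a half for which the weight stays positive. After $O(\log n)$ queries we have an edge of $G$ between $D_t$ and $D_{t'}$, and we add it to $J$. Now every member of $\cR$ is connected in $J$, and by~\eqref{eq:star} so is every minimum cut.

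We compute the counts separately for each tree and add them. View an edge $\{u,v\}$ as a point in the plane, whose coordinates are the positions of $u$ and $v$ in the stored tour. A member that comes from this tree consists of $O(1)$ disjoint intervals of positions. So the edges inside it are the points in $O(1)$ disjoint rectangles. A sweep with a balanced search tree counts the rectangles containing each of the $\tO(n)$ points in $\tO(n)$ time.
\end{proof}

We now run Prim's algorithm on $J$, starting from $r$. In each step it picks an edge of maximum $\cnt$ among the edges with exactly one visited endpoint, and visits the other endpoint. This takes $\tO(n)$ time. Let $r=v_0,v_1,\dots,v_{n-1}$ be the order of the visits.

\begin{lemma}\label{lem:order}
Every minimum cut is an interval of this order.
\end{lemma}

\begin{proof}
At a given step, call a minimum cut \emph{open} if it has both visited and unvisited vertices. We show by induction that every open cut contains the last visited vertex. It follows that no vertex outside a minimum cut is visited between its first and last vertices, which is the lemma.

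Initially no cut is open. Suppose that the invariant holds with last vertex $v$, and that the next vertex is $x$, reached by the edge $e$. A cut that becomes open in this step contains $x$. So it suffices to show that $x$ lies in every cut that is open now, and we may assume that there is one.

\paragraph{Step 1: The intersection of two open cuts is open.} Let $A,B$ be open. Both contain $v$, so they are nested or they cross. The nested case is clear. If they cross, then $A\cap B$, $A\setminus B$ and $B\setminus A$ are minimum cuts by Claim~\ref{cl:cross}. The last two do not contain $v$, so they are not open.

Suppose that $A\cap B$ is not open. It contains $v$, so it is entirely visited. As $A$ and $B$ are open, the sets $A\setminus B$ and $B\setminus A$ contain unvisited vertices, and hence they are entirely unvisited. The first visited vertex of $A\cap B$ is not $r$, so it was reached by an edge of $G$ from an earlier vertex. That earlier vertex must lie outside $A\cup B$. This contradicts Claim~\ref{cl:cross}.

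\paragraph{Step 2: The vertex $x$ lies in every open member of $\cR$.} By Step 1, the intersection $I$ of all open cuts is an open minimum cut. Since $J[I]$ is connected, it has an edge $f$ with exactly one visited endpoint. Let $N$ be the number of open members of $\cR$, counted with repetitions. Then $\cnt(f)\ge N$, and so $\cnt(e)\ge N$ by the choice of $e$. Every member that contains both endpoints of $e$ is open. Therefore all $N$ open members contain both endpoints of $e$.

\paragraph{Step 3: The vertex $x$ lies in every open cut.} Let $S$ be open, and write $S=A\cup B$ as in~\eqref{eq:star}. If neither $A$ nor $B$ were open, then both would be entirely visited or both entirely unvisited, because they intersect. Then $S$ would not be open. So one of them is open, and it contains $x$ by Step 2.
\end{proof}

\subsection{From Intervals to the Cactus}

Place the points $1,\dots,n$ on a circle, and draw the interval $\{v_a,\dots,v_{b-1}\}$ as the chord between $a$ and $b$. Two intervals cross exactly when their chords have four distinct endpoints that alternate around the circle. Call a chord \emph{tight} if its interval is a minimum cut. By Claim~\ref{cl:cross}, if two tight chords cross, then all six chords on their endpoints are tight.

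Consider the components of the crossing graph of $\cR$, with repetitions removed. The \emph{corners} of a component are the endpoints of its members.

\begin{lemma}\label{lem:polygons}
A chord is tight if and only if it joins two corners of one component. Moreover, a chord between corners of a component $\cK$ never crosses a chord between corners of another component $\cK'$.
\end{lemma}

\begin{proof}
By~\eqref{eq:star}, a minimum cut is a member of $\cR$ or the union of two crossing members. In both cases its chord joins two corners of one component.

Conversely, add the members of a component one at a time, so that each crosses an earlier one. We keep the invariant that all chords on the current set $\Gamma$ of corners are tight. Let $xy$ be the next member, and let $h\in\Gamma\setminus\{x,y\}$. There are points of $\Gamma$ strictly on both sides of $xy$, so we can choose $h'\in\Gamma$ on the side opposite to $h$. The tight chords $hh'$ and $xy$ cross. Hence $hx$ and $hy$ are tight, as required.

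For the second statement, observe that a chord $\gamma$ with corners of $\cK$ strictly on both sides crosses some member of $\cK$. Otherwise, each member other than $\gamma$ lies in exactly one of the two closed sides of $\gamma$, and both sides are used. Members on different sides do not cross, and $\gamma$ crosses none of them. So $\cK$ would be disconnected.

Now suppose that a chord on corners of $\cK$ crosses a chord $\gamma'$ on corners of $\cK'$. By the observation, $\gamma'$ crosses a member $\gamma$ of $\cK$. Then $\gamma$ has corners of $\cK'$ strictly on both sides, so it crosses a member of $\cK'$. Hence $\cK=\cK'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:static}]
We have computed $\lambda$, the list $\cR$ and the order. Each member of $\cR$ consists of $O(1)$ intervals of a tour, so range minimum and maximum queries on the ranks of the vertices give its chord.

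We find the components by breadth-first search. View a chord $(a,b)$ as a point in the plane. The chords that cross it are the points in two rectangles. We keep the undiscovered chords in a two-dimensional range tree and delete each chord when it is reported. This takes $\tO(n)$ time.

Let $g_1<\dots<g_{q+1}$ be the corners of a component, and let $C_i=\{v_{g_i},\dots,v_{g_{i+1}-1}\}$. A component with one member has $q=1$, and any other has $q\ge3$. View the corners as a convex polygon. Its sides are the sets $C_i$ and their union. Its diagonals are the unions of at least $2$ and at most $q-1$ consecutive sets.

By Lemma~\ref{lem:polygons}, the minimum cuts are exactly the sides and diagonals of these polygons, and every crossing occurs between diagonals of one polygon. So the sides are uncrossed. When $q\ge3$, the diagonals of a polygon have a connected crossing graph. Indeed, every diagonal crosses one that skips a single corner, and consecutive diagonals of this type cross each other.

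Thus the uncrossed cuts are exactly the sides, and the chains are exactly the sequences $C_1,\dots,C_q$ with $q\ge3$. There are $\tO(n)$ sides, all of them intervals. Sorting them and removing duplicates gives the tree of uncrossed cuts. We then name its nodes and direct its chains as in Section~\ref{sec:prelim}.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We maintain the forests of Lemma~\ref{lem:trees}, and for each of them the structure of Lemma~\ref{lem:table}. After an update, we pass to each structure the weight change, then the edges that leave its forest, and then the edges that enter it. These are $\tO(1)$ operations, which take $\tO(n)$ time.

If the designated forest is not a spanning tree, we output $\lambda=0$ and its components. Otherwise we apply Theorem~\ref{thm:static} to the forests that are spanning trees. Each range query takes $\tO(1)$ time, so this takes $\tO(n)$ time as well. If the assumption of that theorem fails, we stop the computation when its time bound is reached. It does not modify the dynamic structures, so the worst-case bound always holds.

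For a fixed sequence of polynomial length, Lemma~\ref{lem:trees} and a union bound show that all outputs are correct with high probability. Now consider an adaptive adversary, and fix its random choices. Let $\sigma$ be the sequence it produces when all outputs are correct. The correct output is a function of the graph, so $\sigma$ does not depend on our random choices. Up to the first wrong output, the real execution coincides with the execution on $\sigma$. Hence the same error bound applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
After each update we process the cactus in $\tO(n)$ time. The node other than $V$ with the smallest name is a minimum cut. The number of minimum cuts is the number of uncrossed cuts, plus $\binom q2-1$ for each chain of length $q$.

Give each uncrossed cut a charge of $1$, and give $V$ charge $0$. If an uncrossed cut is the $i$th set in a chain of length $q$, add $i(q-i+1)-2$ to its charge. This is the number of cuts in the component of that chain that contain it. Let $N(U)$ be the total charge of a node $U$ and its ancestors.

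The number of minimum cuts containing a vertex $u$ is $N(U_u)$, where $U_u$ is the node that stores $u$. Let $U$ be the lowest common ancestor of $U_u$ and $U_v$. The number of minimum cuts containing both $u$ and $v$ is $N(U)$, plus $i(q-j+1)-1$ if $U$ has a chain with the two vertices in $C_i$ and $C_j$, $i<j$. Ancestor queries find these quantities in $O(\log n)$ time. The number of cuts that separate $u$ and $v$ is the sum of their two counts minus twice the joint count.
\end{proof}

\begin{thebibliography}{HKMR25}\small
\bibitem[BG81]{BG81} P. A. Bernstein and N. Goodman. Power of natural semijoins. \emph{SIAM J. Comput.}, 1981.
\bibitem[DG23]{DG23} M. Dory and M. Ghaffari. A nearly time-optimal distributed approximation of minimum cost $k$-edge-connected spanning subgraph. \emph{SODA}, 2023. arXiv:2211.04994.
\bibitem[DKL76]{DKL76} E. A. Dinits, A. V. Karzanov, and M. V. Lomonosov. On the structure of a family of minimum weighted cuts in a graph. \emph{Studies in Discrete Optimization}, 1976.
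\bibitem[dVC25]{dVC25} T. de Vos and A. B. G. Christiansen. Tree-packing revisited: Faster fully dynamic min-cut and arboricity. \emph{SODA}, 2025.
\bibitem[EGIN97]{EGIN97} D. Eppstein, Z. Galil, G. F. Italiano, and A. Nissenzweig. Sparsification---a technique for speeding up dynamic graph algorithms. \emph{J. ACM}, 1997.
\bibitem[EHL26]{EHL26} A. El-Hayek, M. Henzinger, and J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. \emph{SODA}, 2026. arXiv:2512.13105.
\bibitem[Fre85]{Fre85} G. N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. \emph{SIAM J. Comput.}, 1985.
\bibitem[Gab91]{Gab91} H. N. Gabow. Applications of a poset representation to edge connectivity and graph rigidity. \emph{FOCS}, 1991.
\bibitem[GH26]{GH26} I. Gholami and M. Hajiaghayi. Linear minimum cut and near-linear single-source shortest paths. arXiv:2611.34911, 2026.
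\bibitem[GHN+23]{GHN23} G. Goranci, M. Henzinger, D. Nanongkai, T. Saranurak, M. Thorup, and C. Wulff-Nilsen. Fully dynamic exact edge connectivity in sublinear time. \emph{SODA}, 2023.
\bibitem[GHT18]{GHT18} G. Goranci, M. Henzinger, and M. Thorup. Incremental exact min-cut in polylogarithmic amortized update time. \emph{ACM Trans. Algorithms}, 2018. arXiv:1611.06500.
\bibitem[GMW20]{GMW20} P. Gawrychowski, S. Mozes, and O. Weimann. Minimum cut in $O(m\log^2n)$ time. \emph{ICALP}, 2020.
\bibitem[GMW21]{GMW21} P. Gawrychowski, S. Mozes, and O. Weimann. A note on a recent algorithm for minimum cut. \emph{SOSA}, 2021.
\bibitem[HHS24]{HHS24} Z. He, S.-E. Huang, and T. Saranurak. Cactus representation of minimum cuts: Derandomize and speed up. \emph{SODA}, 2024.
\bibitem[HK99]{HK99} M. Henzinger and V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. \emph{J. ACM}, 1999.
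\bibitem[HKMR25]{HKMR25} M. Henzinger, E. Kosinas, R. M\"unk, and H. R\"acke. Efficient contractions of dynamic graphs -- with applications. arXiv:2509.05157, 2025.
\bibitem[HKNS15]{HKNS15} M. Henzinger, S. Krinninger, D. Nanongkai, and T. Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. \emph{STOC}, 2015.
\bibitem[Kar99]{Kar99} D. R. Karger. Random sampling in cut, flow, and network design problems. \emph{Math. Oper. Res.}, 1999.
\bibitem[Kar00]{Kar00} D. R. Karger. Minimum cuts in near-linear time. \emph{J. ACM}, 2000.
\bibitem[Ken26]{Ken26} Y. Kenneth-Mordoch. Faster pseudo-deterministic minimum cut. arXiv:2602.14550, 2026.
\bibitem[KK26]{KK26} Y. Kenneth-Mordoch and R. Krauthgamer. Fully dynamic edge connectivity in $\tO(n^{12/13})$ time. arXiv:2607.10689, 2026.
\bibitem[KP09]{KP09} D. R. Karger and D. Panigrahi. A near-linear time algorithm for constructing a cactus representation of minimum cuts. \emph{SODA}, 2009.
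\bibitem[LS11]{LS11} J. {\L}\k{a}cki and P. Sankowski. Min-cuts and shortest cycles in planar graphs in $O(n\log\log n)$ time. \emph{ESA}, 2011.
\bibitem[MN20]{MN20} S. Mukhopadhyay and D. Nanongkai. Weighted min-cut: Sequential, cut-query, and streaming algorithms. \emph{STOC}, 2020.
\bibitem[NW61]{NW61} C. St. J. A. Nash-Williams. Edge-disjoint spanning trees of finite graphs. \emph{J. London Math. Soc.}, 1961.
\bibitem[ST83]{ST83} D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 1983.
\bibitem[Tar97]{Tar97} R. E. Tarjan. Dynamic trees as search trees via Euler tours, applied to the network simplex algorithm. \emph{Math. Program.}, 1997.
\bibitem[Tho07]{Tho07} M. Thorup. Fully-dynamic min-cut. \emph{Combinatorica}, 2007.
\bibitem[TK00]{TK00} M. Thorup and D. R. Karger. Dynamic graph algorithms with applications. \emph{SWAT}, 2000.
\bibitem[Tut61]{Tut61} W. T. Tutte. On the problem of decomposing a graph into $n$ connected factors. \emph{J. London Math. Soc.}, 1961.
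\bibitem[Wil05]{Wil05} R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theor. Comput. Sci.}, 2005.
\end{thebibliography}

\appendix

\section{Lower Bounds}\label{sec:lb}

We encode inner products in the minimum cut of a graph. This proves Theorem~\ref{thm:lb}, and it also gives a short proof of the known OMv bound. Both reductions apply to randomized algorithms. The update sequences do not depend on the answers, so the majority of logarithmically many independent copies makes all answers correct with high probability.

\subsection{The Construction}

Let $x_1,\dots,x_N\in\{0,1\}^d$ be fixed vectors, set $x_0=x_{N+1}=0$, and let $u\in\{0,1\}^d$ be a query vector. Write $|x|$ for the number of ones in $x$. The graph has vertices $s_0,\dots,s_N$, and vertices $y_j,z_j$ for $1\le j\le d$. It has three types of edges, and weights placed on the same pair add up.
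\begin{itemize}
\item \textbf{Light edges} have weight $1$. For $0\le i\le N$, join $s_i$ to $z_j$ if $x_{i+1}[j]-x_i[j]=1$, and to $y_j$ if $x_{i+1}[j]-x_i[j]=-1$. These differences sum to zero, so $y_j$ and $z_j$ have the same number $R_j$ of light edges. Let $R=\sum_jR_j$ and $B=R+2d+1$.
\item \textbf{Path edges} join $s_{t-1}$ to $s_t$ with weight $B+|x_t|$, for $1\le t\le N$.
\item \textbf{Switch edges} have weight $2B$. If $u[j]=1$, they join $y_j$ to $s_0$ and $z_j$ to $s_N$. If $u[j]=0$, they join $y_j$ to $s_N$ and $z_j$ to $s_0$.
\end{itemize}
There are $N+1+2d$ vertices and $O(Nd)$ edges, of weight $O(Nd)$. Changing $u$ takes $O(d)$ updates.

\begin{claim}\label{cl:gadget}
The cut that contains the $t$th path edge and no other path or switch edge has weight $B+R+2\langle x_t,u\rangle<2B$. Every other cut has weight at least $2B$.
\end{claim}

\begin{proof}
The path and switch edges form a spanning tree. A cut that is not of the stated form contains a switch edge or two path edges, so its weight is at least $2B$.

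Consider the cut at the $t$th path edge, and fix $j$. Let $P$ and $Q$ be the numbers of light edges from $\{s_0,\dots,s_{t-1}\}$ to $z_j$ and to $y_j$, respectively. Then $P-Q=x_t[j]$. If $u[j]=1$, the number of light edges at $y_j$ and $z_j$ that cross the cut is $P+(R_j-Q)=R_j+x_t[j]$. If $u[j]=0$, it is $(R_j-P)+Q=R_j-x_t[j]$. Summing over $j$ gives $R+2\langle x_t,u\rangle-|x_t|$, and the path edge adds $B+|x_t|$.
\end{proof}

\subsection{Sparse Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
In the Orthogonal Vectors problem we are given two sets of $L$ vectors in $\{0,1\}^d$, and we ask whether some vector of the first is orthogonal to some vector of the second. For $d=\lceil\log^2L\rceil$, SETH rules out time $O(L^{2-\delta})$ for every $\delta>0$~\cite{Wil05}.

Suppose that we have an algorithm with preprocessing time $O(n^c)$, where $c\ge1$, and amortized update and query time $O(n^{1-\epsilon})$, where $0<\epsilon<1$. Split the first set into $O(L/N)$ groups of $N=\lceil L^{1/(2c)}\rceil$ vectors, repeating vectors if needed, and build the graph for each group. It has $n=\Theta(N)$ vertices, $\tO(n)$ edges and weights $\tO(n)$. For each group and each vector $u$ of the second set, set the switch edges and query $\lambda$. By Claim~\ref{cl:gadget}, $\lambda=B+R$ exactly when $u$ is orthogonal to a vector of the group. The total time is
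\[
\tO\!\left(\frac LN\left(N^c+LdN^{1-\epsilon}\right)\right)=\tO\!\left(L^{3/2}+L^{2-\epsilon/(2c)}\right),
\]
which contradicts SETH.
\end{proof}

\subsection{Dense Graphs}

For completeness, we derive the bound of Nanongkai and Saranurak from the same graph. Under the OMv conjecture, the following cannot be done in $O(N^{3-\epsilon})$ time, even after polynomial preprocessing of a Boolean $N\times N$ matrix $A$: receive $N$ pairs of Boolean vectors $u,u'$ one at a time, and decide for each whether $u'^{\top}Au>0$~\cite{HKNS15}.

Take $d=N$, and let $x_t$ be the complement of the $t$th row of $A$. Then $\langle x_t,u\rangle=|u|-(Au)_t$. Given a pair $u,u'$, set the switch edges according to $u$, and temporarily add $B$ to the $t$th path edge whenever $u'[t]=0$. By Claim~\ref{cl:gadget}, we have $\lambda<B+R+2|u|$ exactly when $u'^{\top}Au>0$. The graph has $n=3N+1$ vertices, and we use $O(N^2)$ updates and $N$ queries in total. So $O(n^{1-\epsilon})$ update time and $O(n^{2-\epsilon})$ query time together refute the conjecture.

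\end{document}
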